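# Composition and differentiation of arbitrary surreal numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a composition law and a compatible derivation on the whole field **No** of surreal numbers. Every surreal number becomes a monotone function of a positive infinite variable, with Taylor expansions and the chain rule. Both operations respect infinite sums and all hyperexponentials. The positive infinite numbers form an ordered group under composition, with exactly three conjugacy classes.

## 1. Introduction

Write $\mathbf P=\{b\in\mathbf{No}:b>\mathbb R\}$. Van der Hoeven conjectured that surreal numbers are the values at $\omega$ of formal germs that can be differentiated and composed [vdH2, ADH2]. Berarducci and Mantova asked whether **No** has any composition with a compatible derivation [BM2]. This problem motivates *Surreal substructures* [BH0, §1.2]. The best previous results are the following.

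- Berarducci and Mantova constructed a derivation on **No** [BM1] and proved that it is compatible with no composition. They constructed a composition on the subfield of omega-series [BM2], whose monotonicity was proved by Mantova [M].
- Bagayoko and van der Hoeven defined hyperlogarithms $L_\gamma$ and hyperexponentials $E_\gamma$ on $\mathbf P$ [BH1]. They described every number by a possibly infinitely nested expression in them [BH2].
- Bagayoko constructed a derivation and a composition on the *finitely nested* hyperseries [B1]. He showed that these give an ordered group with three conjugacy classes [B3].
- For infinitely nested numbers, he constructed right composition with *atomic* arguments on subfields of bounded strength [B2].

The problem for **No** itself is recorded as open in [B2, B3]. We solve it. Below, $\mathbb L$ is the field of logarithmic hyperseries, which contains all $L_\gamma$.

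**Theorem.** *There are a derivation $\partial$ of* **No** *and a map $\circ:\mathbf{No}\times\mathbf P\to\mathbf{No}$ such that, for all $f\in\mathbf{No}$ and $b,c\in\mathbf P$:*

1. *$\partial$ is strongly linear and surjective, with kernel $\mathbb R$. Moreover $\partial\omega=1$, $\partial b>0$, and $\partial(g(b))=g'(b)\,\partial b$ for $g\in\mathbb L$.*
2. *$f\mapsto f\circ b$ is a strongly linear automorphism of the ordered exponential field* **No**, *commuting with every $L_\gamma$ and $E_\gamma$.*
3. *$\omega\circ b=b$, $f\circ\omega=f$, and $(f\circ b)\circ c=f\circ(b\circ c)$.*
4. *$\partial(f\circ b)=(\partial f\circ b)\,\partial b$.*
5. *If $\partial f>0$ and $b<c$, then $f\circ b<f\circ c$.*
6. *If $\delta\prec b$ and $(\partial m\circ b)\delta\prec m\circ b$ for all $m\in\operatorname{supp}f$, then*
$$f\circ(b+\delta)=\sum_{k\ge0}(\partial^kf\circ b)\,\delta^k/k!.$$
7. *$(\mathbf P,\circ,<)$ is a bi-ordered group in which all elements $>\omega$ are conjugate.*

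The derivation is canonical. The composition depends on a choice made in Proposition 13, and we do not claim that it is unique.

We obtain $\circ$ from a group of automorphisms acting sharply transitively on $\mathbf P$. Taylor's formula defines such maps on convex subgroups of monomials, and Theorem 16 extends them to **No**. The main difficulty is to match infinitely nested numbers coherently. One periodic kind of nesting, $E_\alpha(\varphi-1/E_\alpha(\varphi-\cdots))$, needs a different matching from all others.

## 2. Background

We work in NBG with global choice. We write $\mathbf{No}=\mathbb R[[\mathbf{Mo}]]$, and $d(f)$ is the dominant monomial of $f$. *Well-based* means reverse well-ordered. *Strongly linear* means $\mathbb R$-linear and preserving summable families and their sums.

The letters $F,F',H$ denote nontrivial convex subgroups of $\mathbf{Mo}$, and $K_F=\mathbb R[[F]]$. The convex subgroup generated by $X$ is $\langle X\rangle$. The letter $\alpha$ denotes an ordinal $\omega^\mu$; it is a *limit power* if $\mu$ is a nonzero limit.

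We use the following results of [DHK, BHK, BH1]; see also [B2, §2].

**(F1)** $\mathbb L=\bigcup_\alpha\mathbb L_{<\alpha}$ is an H-field with composition, where $\mathbb L_{<\alpha}$ has monomials $\prod_{\gamma<\alpha}L_\gamma^{r_\gamma}$. For $f\in\mathbf P$, evaluation $g\mapsto g(f)$ is a strongly linear ordered field embedding, compatible with composition. It sends the above monomial to $\exp\sum r_\gamma L_{\gamma+1}f$. Taylor's formula holds for $g(f+\delta)$ when $\delta\prec f$. Each $L_\gamma$ is an increasing bijection of $\mathbf P$, with inverse $E_\gamma$; here $L_0=\mathrm{id}$ and $L_1=\log$.

**(F2)** $L_\gamma'=\prod_{\rho<\gamma}L_\rho^{-1}$ and $L_{\alpha\omega}L_\alpha=L_{\alpha\omega}-1$. Also $L_\rho L_\gamma\sim L_{\gamma+\rho}$, with equality if $\gamma=\alpha\xi$ and $\rho<\alpha\omega$. For $\gamma\le\rho$ we have $L_\rho E_\gamma\in\mathbb L$, and for $\gamma<\alpha$ we have $(L_\alpha E_\gamma)'\in\mathbb L_{<\alpha}$.

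**(F3)** Let $\mathbf{Mo}_\alpha=\{a\in\mathbf P: L_\gamma a\in\mathbf{Mo}\text{ for all }\gamma<\alpha\}$. Write $f\approx_\alpha h$ if $L_\gamma f\asymp L_\gamma h$ for some, hence all large, $\gamma<\alpha$. The class of $f$ is convex and contains exactly one element $d_\alpha f$ of $\mathbf{Mo}_\alpha$. The map $L_\alpha$ permutes $\mathbf{Mo}_{\alpha\omega}$.

**(F4)** For $\alpha\ge\omega$:

- $f\approx_\alpha h$ if and only if $L_\alpha f-L_\alpha h\prec1/L_\gamma f$ for some $\gamma<\alpha$;
- $f\in\mathbf{Mo}_\alpha$ if and only if $\operatorname{supp}L_\alpha f\succ1/L_\gamma f$ for all $\gamma<\alpha$.

Put $\ell_\gamma=L_\gamma\omega$; these are monomials. Elements of $\mathbf{Mo}_\omega$ are *log-atomic*. When $\alpha=1$ we allow all positive arguments, with $E_1=\exp$, $d_1=d$, and $\approx_1$ equal to $\asymp$. Our last input is [BH2, §5 and Theorem 1.1].

**(F5)** Every monomial $m\ne1$ has a unique *expansion* $e^\psi(\ell_\beta)^{\pm1}$ or $e^\psi(L_\beta E_\alpha u)^{\pm1}$, where $\beta\omega<\alpha$ and $E_\alpha u\in\mathbf{Mo}_\alpha\setminus L_{<\alpha}\mathbf{Mo}_{\alpha\omega}$, subject to the following rule. If $\log m$ has a last term $\pm b$ with $b$ log-atomic, then the bracket is $e^b$, and $\alpha\ge\omega$ in the second form. Otherwise $\alpha=1$, $\psi=0$ and $u=|\log m|$.

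A *branch* is a sequence of monomials, each lying in $\operatorname{supp}\psi\cup\operatorname{supp}u$ for its predecessor. In an infinite branch, all but finitely many terms are *good*: they are the last monomial of that $u$, have coefficient $\pm1$ there, are not in that $\operatorname{supp}\psi$, and have $\beta=0$ in their own expansion.

**Lemma 1.**

(a) *$K_F$ is closed under evaluation of elements of $\mathbb L$.*

(b) *Let $\partial$ be a strongly linear derivation of* **No** *with $\partial\log f=\partial f/f$, and with $\partial L_\alpha a=L_\alpha'(a)\partial a$ for all $\alpha$ and $a\in\mathbf{Mo}_\alpha$. Then $\partial(g(f))=g'(f)\partial f$ for $g\in\mathbb L$.*

(c) *Let $\sigma$ be a strongly linear self-embedding of* **No** *commuting with $\log$. Suppose $\sigma L_\gamma a=L_\gamma E_\alpha\sigma L_\alpha a$ for all $\alpha$, all $a\in\mathbf{Mo}_\alpha$ and all large $\gamma<\alpha$. Then $\sigma$ commutes with $\mathbb L$.*

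*Proof.* By (F1), each assertion holds for $\mathbb L_{<\alpha}$ once it holds for all $L_\gamma$ with $\gamma<\alpha$. By induction and Cantor normal form, it remains to treat $L_\alpha$ for $\alpha\ge\omega$. Put $a=d_\alpha f$, $t=L_\gamma a$ and $g=L_\alpha E_\gamma$, with $\gamma<\alpha$ large. Then
$$L_\alpha f=L_\alpha a+\sum_{k\ge1}g^{(k)}(t)(L_\gamma f-t)^k/k!,\qquad g^{(k)}\in\mathbb L_{<\alpha}.$$
For (a), the support of $L_\alpha a$ lies between $1/t$ and $t$. For (b) and (c), apply $\partial$ or $\sigma$ termwise and use Taylor's formula again. ∎

The next lemma is a form of van der Hoeven's iteration theorem [vdH1].

**Lemma 2.** *For $m$ in a class $X$ of monomials, let $\theta(m)\subseteq X$ be a set of monomials $\prec m$. Suppose $(n)_{m\in S,\,n\in\theta(m)}$ is summable for every well-based $S\subseteq X$. Then for such $S$, the endpoints of the finite sequences with $m_0\in S$ and $m_{i+1}\in\theta(m_i)$ form a summable family.*

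*Proof.* Otherwise there is a *bad* list $c_0,c_1,\dots$: distinct sequences with nondecreasing endpoints. Choose each $c_i$ in turn as short as possible. Almost all have more than one term; let $c_i^-$ omit the last. If some list $c^-_{i_0},c^-_{i_1},\dots$ with $i_0<i_1<\cdots$ were bad, prefixing it by $c_0,\dots,c_{i_0-1}$ would contradict minimality. So the endpoints of the distinct $c_i^-$ are summable. By hypothesis so are those of the $c_i$, a contradiction. ∎

**Lemma 3.** *Let $A:\mathbb R[[X]]\to\mathbb R[[Y]]$ be strongly linear, and suppose $m\mapsto d(Am)$ is an increasing bijection $X\to Y$. Then $A$ has a strongly linear inverse.*

*Proof.* Let $A_0$ send each monomial $m$ to the leading term of $Am$. Write $A=A_0(1-B)$. Then $Bm\prec m$, so $\sum B^k$ is strongly linear by Lemma 2. ∎

## 3. Paths

If $\alpha=\alpha'\omega$, the *$\alpha$-shifts* are the maps $f\mapsto L_{\alpha'}^kf=E_\alpha(L_\alpha f-k)$, for $k\in\mathbb Z$. If $\alpha$ is a limit power, the only shift is the identity. Shifts preserve $\approx_\alpha$ and $\mathbf{Mo}_\alpha$. By (F2), each $L_\gamma$ with $\gamma<\alpha$ agrees with a fixed shift modulo $\approx_\alpha$.

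For $c\in\mathbf{Mo}_{\alpha\omega}$, join $c$ to $L_\alpha c$ by an *edge of strength $\alpha$*. The components of the resulting graph on $\mathbf{Mo}_\omega$ are called *families*. The family of $a\in\mathbf{Mo}_\alpha$ contains its shifts and all $L_\gamma a$ with $\gamma<\alpha$. For $\alpha\ge\omega$, call $a\in\mathbf{Mo}_\alpha$ *primitive of strength $\alpha$* if none of its shifts is in $\mathbf{Mo}_{\alpha\omega}$.

Edges of strength $<\alpha$ change $d_\alpha$ only by a shift. Edges of strength $\ge\alpha$ have both ends in $\mathbf{Mo}_{\alpha\omega}$. Hence, if $a$ is primitive, every member $m$ of its family has $d_\alpha m$ a shift of $a$, and the family misses $\mathbf{Mo}_{\alpha\omega}$. So the family determines $\alpha$, and it determines $L_\alpha a$ up to an integer.

**Lemma 4.** *The family of a log-atomic $m$ contains $\omega$ or a primitive $a$. Correspondingly, some $g\in\mathbb L$, injective on $\mathbf P$, sends $m$ to some $\ell_\beta$ or to $L_\alpha a$.*

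*Proof.* By (F5), $m=\ell_\beta$ or $m=L_\beta E_\alpha u$. If $E_\alpha u$ is not primitive, then $u=c+k$ with $0\ne k\in\mathbb Z$ and $c\in\mathbf{Mo}_{\alpha\omega}$ in the same family. Continue with $c$. This is a branch step that is not good, so the process stops. Compose the maps $L_\alpha E_\beta-k$ that occur. ∎

If the family of $m$ contains a primitive $a$ of strength $\alpha$, we say that $m$ has *strength* $\alpha$ and *argument* $u(m)=L_\alpha a$. A monomial that is not log-atomic has strength $1$ and argument $\log m$. The *children* of $m$ are the elements of $\operatorname{supp}u(m)\setminus\{1\}$. Members of the family of $\omega$ have strength $\infty$ and no children.

A child $p$ of $m$ satisfies $\log p\prec\log m$. If $m$ has strength $\alpha$ with $\omega\le\alpha<\infty$, then (F4) gives
$$u(m)\asymp L_\alpha m,\qquad p^{\pm1}\prec L_\gamma m\quad(\gamma<\alpha).\tag{1}$$

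A *path* is a sequence of monomials, each a child of its predecessor. A *spine* is an infinite path $(m_j)$, with strengths $\alpha_j$, such that
$$m_j=L_{\beta_j}E_{\alpha_j}(\varphi_j+\epsilon_jm_{j+1}),\qquad \epsilon_j=\pm1,\qquad m_{j+1}\prec\operatorname{supp}\varphi_j.$$
Here $\beta_j=1$ if $\alpha_j>1=\alpha_{j-1}$, and $\beta_j=0$ otherwise. When $\alpha_j>1$, we require $a_j=E_{\beta_j}m_j$ to be primitive. The *code* of the spine is $(\alpha_j,\beta_j,\epsilon_j,\varphi_j)_j$.

**Lemma 5.** *Every infinite path has a tail that is a spine.*

*Proof.* We turn the path into a branch. Delete each log-atomic $m_j$ for which $m_{j-1}$ has strength $1$ and $\pm m_j$ is the last term of $\log m_{j-1}$. In that case the bracket in the expansion of $m_{j-1}$ is $e^{m_j}$, which has the same children as $m_j$. Whenever a non-primitive $E_\alpha u$ with $\alpha\ge\omega$ occurs, insert the steps from the proof of Lemma 4. Eventually all terms of this branch are good, and then nothing is inserted. Goodness gives exactly the stated form. ∎

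Call an index $j$ *trivial* if $\varphi_j=0$ and $\epsilon_j=1$. In a spine:
$$\text{trivial }j\text{ satisfy }\alpha_{j+1}\le\alpha_j,\quad\text{and infinitely many }j\text{ are nontrivial.}\tag{2}$$
Indeed, for trivial $j$ we have $m_{j+1}\notin\mathbf{Mo}_{\alpha_j\omega}$ by (F3), which gives the inequality. If all large $j$ were trivial, then eventually $\alpha_j=\alpha$ and $m_{j+1}=L_\alpha m_j\in\mathbf{Mo}_\alpha$. This would force $m_j\in\mathbf{Mo}_{\alpha\omega}$.

The *dominant path* from $m\succ1$ always takes the largest child. By (2) it is finite, so it ends in the family of $\omega$. Consequently every $f\in\mathbf P$ satisfies $L_\gamma f-\ell_\gamma\prec1$ for all large $\gamma$.

**Lemma 6 (induction).** *Let $X\ni1$ be closed under children, and let $Y\subseteq X$. Suppose:*

(i) *$m\in Y$ whenever $m\in X$ and all its children are in $Y$;*

(ii) *every spine in $X$ with all $\operatorname{supp}\varphi_j\subseteq Y$ meets $Y$.*

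*Then $Y=X$.*

*Proof.* Otherwise start outside $Y$ and repeatedly take the largest child outside $Y$. A tail of this path contradicts (ii). ∎

## 4. The derivation

We sum over paths, following the idea of [S, BM1]. For $f\in\mathbf P$ put
$$\Lambda(f)=d\big(L_\alpha'(\omega)/L_\alpha'(f)\big)=d\Big(\exp\sum_{\gamma<\alpha}(L_{\gamma+1}f-\ell_{\gamma+1})\Big).$$
This is independent of $\alpha$ for large $\alpha$. It depends only on $d(f)$ and is strictly increasing in $d(f)$. For $\alpha\ge\omega$ we have $h\log h\preccurlyeq1/L_\alpha'(h)\preccurlyeq h(\log h)^2$. Using this, and differentiating $L_\alpha L_\gamma\sim L_\alpha$ for large $\alpha$, we get
$$\Lambda(h)\prec h^2\Lambda(f),\qquad \Lambda(L_\gamma f)\asymp L_\gamma'(f)\Lambda(f)\qquad(f,h\in\mathbf P).\tag{3}$$

Put $w(m)=m$ if $m$ has strength $1$, and $w(m)=\Lambda(m)/\Lambda(u(m))\asymp1/L_\alpha'(m)$ if $m$ has strength $\alpha$ with $\omega\le\alpha<\infty$. A path $\pi=(m_0,\dots,m_k)$ is *terminal* if $m_k$ is in the family of $\omega$. Its *value* is the monomial
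$$v(\pi)=w(m_0)\cdots w(m_{k-1})\Lambda(m_k).$$
Its coefficient $c(\pi)$ is the product of the coefficients of $m_{i+1}$ in $u(m_i)$.

By (1), each factor $w(m_i)m_{i+1}/m_i$ lies between $1$ and $|\log m_i|^3$. Hence, for any set of terminal paths, there is a single monomial $\ell=L_\alpha'(\omega)$ such that each of them satisfies
$$m_0\ell\preccurlyeq v(\pi)\preccurlyeq m_0|\log m_0|^N\ell\quad\text{for some }N\in\mathbb N.\tag{4}$$

The terminal paths from $m$ correspond bijectively to the terminal paths from the monomials of $\operatorname{supp}\log m$, and values are divided by $m$ under this correspondence. For strength $1$, delete $m$. For log-atomic $m$, replace $m$ by $\log m$.

**Lemma 7.** *The values of the terminal paths starting in a well-based set $S$ are summable.*

*Proof.* Call $m$ *tame* if this holds for $S=\{m\}$. First suppose all elements of $S$ are tame. If summability fails, there are paths $\pi_i$ with nondecreasing values and strictly decreasing starting points $m_i$. Let $\pi_i$ correspond to a path from $p_i\in\operatorname{supp}\log m_i$. The values $v(\pi_i)/m_i$ increase strictly and $m_0$ is tame, so some $p_i$ is not in $\operatorname{supp}\log m_0$. Then $\log(m_0/m_i)\succcurlyeq p_i$, and (4) gives the contradiction
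$$v(\pi_i)\preccurlyeq m_ip_i^2\ell\prec m_0\ell\preccurlyeq v(\pi_0).$$

It follows that $m$ is tame if and only if its children are, and if and only if the monomials of $\log m$ are. By Lemma 6, it remains to exclude a spine $(m_j)$ of non-tame monomials with all $\operatorname{supp}\varphi_j$ tame.

Take distinct terminal paths $\pi_i$ from $m_0$ with nondecreasing values. Only finitely many leave the spine at any given index. Say $\pi_0$ leaves it at $j$, passing to $p\succ m_{j+1}$, and take $\pi_i$ following it through $m_{j+2}$. The part of $\pi_i$ from $m_{j+1}$ corresponds to a path from a non-tame $r\in\operatorname{supp}\log m_{j+1}$. Since $p$ is tame, $r\notin\operatorname{supp}\log p$. So $p\succ m_{j+1}r^2$, and (4) again gives $v(\pi_i)\prec v(\pi_0)$. ∎

Define $\partial m=\sum_\pi c(\pi)v(\pi)$, summing over terminal paths from $m$, and extend by strong linearity. Write $\partial_y=\partial/\partial y$, meaning $\partial_yf=(\partial f)/(\partial y)$.

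**Proposition 8.** *Part 1 of the Theorem holds. Moreover $\partial_yK_F\subseteq K_F$ for $y\in K_F\setminus\mathbb R$.*

*Proof.* The correspondence of paths gives $\partial m=m\,\partial\log m$. So $\partial$ is a derivation compatible with $\log$, and $\partial\omega=1$. The ratio $\partial m/\Lambda(m)$ is constant on each family. For $a\in\mathbf{Mo}_\alpha$, it equals $\partial L_\alpha a/\Lambda(L_\alpha a)$. This holds by definition if $a$ is primitive; otherwise $L_\alpha a$ is, up to an integer, in the family of $a$. Since $L_\alpha'(a)$ is a monomial, (3) gives $\partial L_\alpha a=L_\alpha'(a)\partial a$. Apply Lemma 1(b).

We claim that a terminal path from $m\succ1$ has value $\preccurlyeq\Lambda(m)$, with equality exactly for the dominant path. Induct on its length, using $w(m)=\Lambda(m)/\Lambda(u(m))$. If the next monomial $p$ is infinite, use monotonicity of $\Lambda$. If $p\prec1$, the rest of the path has value
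$$\preccurlyeq p\Lambda(\log(1/p))=p^2\Lambda(1/p)\prec\Lambda(f)\quad\text{for every }f\in\mathbf P.$$
This proves the claim, and shows that $0<\partial f\asymp\Lambda(f)$ for $f\in\mathbf P$. Thus **No** is an H-field with constants $\mathbb R$. In particular $f\prec h\not\asymp1$ implies $\partial f\prec\partial h$ [ADH1].

If $1\prec z\in F$, all values of paths in $F$ lie in $\Lambda(z)F$, by (3). This proves the last assertion.

For surjectivity, let $t$ be a monomial. Choose $\gamma$ so large that some $\ell_{\rho+1}$ with $\rho<\gamma$ is not in $\operatorname{supp}\log t$. Put $y=\ell_\gamma$ and $s=t/\partial y$. Then $\log s\succ\log y$, so $h=s/\partial_ys\prec y$. Hence $\partial_y(sh)=s+s\,\partial_yh\sim s$. Therefore $m\mapsto d(\partial m)$ maps $\mathbf{Mo}\setminus\{1\}$ onto $\mathbf{Mo}$, and Lemma 3 applies. ∎

Every terminal path leaves a given spine. So along a spine,
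$$\partial m_k=\sum_{j\ge k}\epsilon_k\cdots\epsilon_{j-1}\,w(m_k)\cdots w(m_j)\,\partial\varphi_j,\qquad w(m_j)=\frac1{(L_{\alpha_j}E_{\beta_j})'(m_j)}.\tag{5}$$

## 5. Matching nested numbers

From now on, spines and codes are germs of sequences indexed by large integers. Define $\iota_j=\pm1$ by $m_j^{\iota_j}\succ1$. A *code* $\Phi$ is obtained from the code of a spine by replacing each nonzero $\varphi_j$ by any infinite number of the same sign, keeping the $\iota_j$. It is *realized* if it is itself the code of a spine. Put
$$\Phi_j(x)=L_{\beta_j}E_{\alpha_j}(\varphi_j+\epsilon_jx).$$

A code is *exceptional*, with parameters $(\alpha,\varphi)$, if $\alpha$ is a limit power and, up to reindexing,
$$\Phi_j(x)=\log E_\alpha(\varphi-x)\quad(j\text{ even}),\qquad\Phi_j(x)=e^{-x}\quad(j\text{ odd}).$$
All other codes are *ordinary*.

Let $J_j$ consist of the $x>0$ with $x^{\iota_{j+1}}\succ1$ that also satisfy, if $\iota_{j+1}=-1$,
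$$x\succ1/L_\gamma E_{\alpha_j}\varphi_j\quad\text{for all }\gamma<\alpha_j.\tag{6}$$
By (F4), this says that $E_{\alpha_j}\varphi_j\not\approx_{\alpha_j}E_{\alpha_j}(\varphi_j+\epsilon_jx)$. So we may replace $\varphi_j$ by $\varphi_j+\epsilon_jx$ in (6). Let $J_j^+=\{x\in J_j:x\prec\operatorname{supp}\varphi_j\}$. Put $I_j=J_j^+$ for ordinary codes and $I_j=J_j$ for exceptional ones.

An *orbit* is a sequence $(x_j)_{j\ge k}$ with $x_{j+1}\in I_j$ and $x_j=\Phi_j(x_{j+1})$. It is *strict* if all $x_{j+1}\in J_j^+$. Let $O_k$ be the class of initial terms $x_k$ of orbits. By (F4), a spine is a strict orbit of its code, and for that code $E_{\alpha_j}\varphi_j\in\mathbf{Mo}_{\alpha_j}$ whenever $\iota_{j+1}=-1$.

For $x>0$, infinite if $\alpha_j>1$, put
$$u_j(x)=L_{\alpha_j}d_{\alpha_j}(E_{\beta_j}x),\qquad N_j(x)=\epsilon_j(u_j(x)-\varphi_j).$$

**Lemma 9.** *Let $x'\in J_j$ and $U=\varphi_j+\epsilon_jx'$. If $E_{\alpha_j}V\approx_{\alpha_j}E_{\alpha_j}U$, then $V-U\prec x'$. In particular, $x\asymp\Phi_j(x')$ implies $N_j(x)\sim\Phi_j^{-1}(x)\sim x'$.*

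*Proof.* If $\alpha_j=1$, then $V-U\preccurlyeq1\prec x'$. Otherwise use (F4) and (6). ∎

A *thread* is a sequence of monomials with $n_j^{\iota_j}\succ1$, $N_j(n_j)>0$ and $n_{j+1}=d(N_j(n_j))$. It is *strict* if $n_{j+1}\prec\operatorname{supp}\varphi_j$ for all $j$. By Lemma 9, the dominant monomials of a (strict) orbit form a (strict) thread.

**Lemma 10.**

(a) *A strict thread is eventually a spine with code $\Phi$. This spine is a tail of a path from the first term of the thread.*

(b) *If $\Phi$ is realized and exceptional, every thread is eventually a spine with an exceptional code $(\alpha,\psi)$, where $\varphi-\psi\prec n_j$ for large odd $j$.*

*Proof.* (a) Put $b_j=E_{\alpha_j}u_j(n_j)$. Call $j$ *degenerate* if $\alpha_j=1$ and $b_j$ is log-atomic, or if $\alpha_j>1$ and $b_j$ is not primitive. Then $u_j(n_j)\in\mathbf{Mo}_{\alpha_j\omega}+\mathbb Z$. So $j$ is trivial and $n_{j+1}\in\mathbf{Mo}_{\alpha_j\omega}$. By (2), $j+1$ is then degenerate too, and all later indices are trivial, contradicting (2). Hence no index is degenerate.

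If $\alpha_j=1$, it follows that $n_{j+1}$ is a child of $n_j$. If $\alpha=\alpha_j>1$, follow the dominant path from $n_j$ to its first term $n^*$ of strength $\ge\alpha$. The family of $n^*$ meets $\mathbf{Mo}_\alpha$, and a shortest sequence of edges from $n^*$ to $\mathbf{Mo}_\alpha$ uses only strengths $<\alpha$. All these steps and edges change $d_\alpha$ only by shifts. So $b_j$ is in the family of $n^*$. Thus $n^*$ has strength $\alpha$ and has $n_{j+1}$ as a child.

Concatenating these pieces gives an infinite path, which is eventually a spine. In that spine, $n^*\ne n_j$ would give a trivial step into $n^*$ that increases the strength, contrary to (2). So the path is eventually $(n_j)$, with strengths $\alpha_j$. Its arguments are then $u_j(n_j)$, and its code is $\Phi$.

(b) For even $j$, the numbers $E_\alpha\varphi$ and $b_j$ are distinct elements of $\mathbf{Mo}_\alpha$. By (F4), $1/n_{j+1}\prec n_j$. Hence $n_{j-1}\prec n_{j+1}$. The truncations of $\varphi$ to the monomials $\succ n_{j+1}$ therefore get shorter, and stabilize at some $\psi$. Eventually $\varphi-\psi\preccurlyeq n_{j-1}\prec n_{j+1}$, so the thread is strict for $(\alpha,\psi)$. Apply (a). ∎

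For realized $\Phi$, let $S(\Phi)$ be the class of spines with code $\Phi$ if $\Phi$ is ordinary, and the class of spines described in (b) if $\Phi$ is exceptional. Taking dominant monomials gives maps $O_k\to S(\Phi)$. Conversely, if $R=(n_j)\in S(\Phi)$, then for large $k$ we have $n_k\in O_k$ with image $R$, by Lemma 9 and the second form of (6).

For ordinary codes, the next lemma is a version of results of [BH0, §8] and [BH2, §6].

**Lemma 11.** *Let $\Phi$ be realized. For all large $j$:*

(a) *$O_j$ is convex, is closed under $\asymp$ among positive numbers, and has no cofinal or coinitial subset.*

(b) *If $\Phi$ is ordinary, no element of $\operatorname{supp}\varphi_j$ starts a path having a tail in $S(\Phi)$, up to reindexing.*

(c) *$\Phi_j:O_{j+1}\to O_j$ is bijective.*

(d) *$O_j\to S(\Phi)$ is onto, with convex fibres, and the induced order on $S(\Phi)$ is isomorphic to* **No**.

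*Proof.* (a) Each $I_j$ is a cut defined by sets, and $\Phi_j$ maps it monotonically onto a convex class. Imposing finitely many of the orbit conditions therefore gives a nonempty convex class without cofinal or coinitial subsets. A countable decreasing intersection of such classes is again one [BH0, Proposition 4.18]. Closure under $\asymp$ follows from Lemma 9.

(b) Suppose this fails for infinitely many $j$. Follow a spine in $S(\Phi)$ to such an index, leave it through $\operatorname{supp}\varphi_j$, reach another spine in $S(\Phi)$, and repeat. The resulting path contradicts Lemma 5.

(c) We need $O_{j+1}\subseteq I_j$. For exceptional codes only even $j$ need checking. If $x\in O_{j+1}$, then $1/x$ lies below the $\approx_\alpha$-class of $E_\alpha\varphi$. That class contains every $L_\gamma E_\alpha\varphi$, so (6) holds.

For ordinary codes, the convex class $O_{j+1}$ meets $I_j$. If it is not contained in $I_j$, it contains an element of $\operatorname{supp}\varphi_j$ or some $1/L_\gamma E_{\alpha_j}\varphi_j$. By Lemma 10, this monomial starts a path with a tail in $S(\Phi)$. In the second case the path next enters the family of $E_{\alpha_j}\varphi_j$. Its children lie in $\operatorname{supp}\varphi_j$ if $E_{\alpha_j}\varphi_j$ is primitive, and are the children of $d(\varphi_j)$ otherwise. Each case contradicts (b).

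(d) Surjectivity follows from (c). The fibre over $(n_l)$ is the increasing union, over large $l$, of the classes $\Phi_j\cdots\Phi_{l-1}\{x>0:x\asymp n_l\}$. It is convex, with a countable cofinal and coinitial subset. Apply (a) and [BH0, Theorem 6.7]. ∎

**Lemma 12.** *If two spines have the same code, and one lies in $F$ while the other is disjoint from $F$, then the code is exceptional. Every periodic realized code is exceptional.*

*Proof.* Let $n_j\in F$ and $m_j\notin F$. Then all $\varphi_j\in K_F$. Call $k$ *active* if $\varphi_k\ne0$. For active $k$ we must have $m_{k+1}\prec F$. Hence $\alpha_k>1$, $\alpha_{k+1}=1$, $\varphi_{k+1}=0$ and $\epsilon_{k+1}=-1$. A nontrivial inactive index $j$ has $m_j\prec1$, so it follows an active one. Thus infinitely many indices are active.

For active $k$, put $a_k=E_{\beta_k}m_k\succ F$ and $b_k=E_{\beta_k}n_k\in F$. Since $b_k<a_k$ and $m_{k+1}\prec n_{k+1}$, we get $\epsilon_k=-1$ and
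$$m_{k+1}\le\varphi_k-L_{\alpha_k}f\le n_{k+1}\qquad(b_k\le f\le a_k).$$
So $L_{\alpha_k}$ varies only infinitesimally on $[b_k,a_k]$. This interval contains every $L_\gamma a_k$ with $\gamma<\alpha_k$, so $\alpha_k$ is a limit power. For active $l>k$, it contains $a_l$ and $1/m_{l+1}$, which are not $\approx_{\alpha_l}$-equivalent; so $\alpha_l\le\alpha_k$. We may thus assume that all active strengths equal $\alpha$.

From $b_k<a_l<a_k$ we obtain $-n_{k+1}\le\varphi_l-\varphi_k\le m_{l+1}$. Hence $\varphi_l-\varphi_k\preccurlyeq n_{k+1}\prec n_{l+1}$. This difference lies below both supports, so $\varphi_l=\varphi_k$.

Finally, suppose the next active index $l$ exceeds $k+2$. Then $l-1$ is trivial and $\alpha_{l-1}\ge\alpha$, so $L_\alpha m_{l-1}\succcurlyeq m_l\succ F$. This contradicts $L_\alpha m_{l-1}<\varphi_k$. So the code is exceptional.

Now let the code of $(m_j)$ have period $r$, and take $k$ large with $m_k\succ1$. All $m_{k+ir}$ lie in $O_k$, so some $x\in O_k$ lies below all of them. The image of $x$ in $S(\Phi)$ lies in $\langle d(x)\rangle$, which contains no $m_j$. By the first assertion, $\Phi$ cannot be ordinary. ∎

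**Proposition 13.** *There is an equivalence relation $\equiv$ on spines, invariant under simultaneous reindexing, with the following property. Let $\Phi,\Psi$ be realized codes with the same $\alpha_j,\epsilon_j$, both ordinary or both exceptional. Then $\equiv$ restricts to a bijection $S(\Phi)\to S(\Psi)$. For any two spines, this bijection preserves the order of their $j$-th terms for all large $j$.*

We call equivalent spines *twins*.

*Proof.* We label spines by surreal numbers. Twins will be spines of the same kind, with the same $\alpha_j,\epsilon_j$ and the same label.

*Ordinary codes.* An *orientation* is a germ of signs with $s_{j+1}=\epsilon_js_j$. It orders $S(\Phi)$ by comparing $s_jn_j$ for large $j$. The group $\mathbb Z\times\{\pm1\}$ acts on oriented codes by reindexing and reversal, and this action is freely so by Lemma 12. For one oriented code in each orbit of this action, choose an order isomorphism $S(\Phi)\to\mathbf{No}$. Transport it to the others, negating labels under reversal. Labels of two spines are compared using a common orientation.

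*Exceptional codes.* Fix $\alpha$ and the parity, and order $S(\varphi)=S(\alpha,\varphi)$ by even terms. Let $s$ be the reindexing $(n_j)\mapsto(n_{j-2})$; then $sR>R$. These classes overlap. We need one labelling $\lambda$ that maps every $S(\varphi)$ isomorphically onto **No**, with $\lambda(sR)=\lambda(R)+1$.

The class $O_0$ for $\varphi$ is a final segment of $Z=\{x>0:x\prec L_\gamma E_\alpha\varphi\text{ for all }\gamma<\alpha\}$. Indeed, increasing $x_0$ within $Z$ decreases $x_1$ within $J_0$ and increases $x_2$ within $Z$.

Let $\varphi'\ne\varphi$ and $t=-\log|\varphi-\varphi'|$. The spine of an orbit $(x_j)$ for $\varphi$ lies in $S(\varphi')$ exactly when $x_j<t$ for some even $j$. If this ever happens, then $t\in Z$ by (F4), so $t\in O_0$. Let $R$ be the spine of $t$. Then $S(\varphi)\cap S(\varphi')$ is the initial segment with cofinal subset $\{s^nR:n\in\mathbb N\}$.

Any order isomorphic to **No**, with an automorphism $s>\mathrm{id}$, is isomorphic to $(\mathbf{No},x\mapsto x+1)$. To see this, note that the convex hulls of the $s$-orbits form an order isomorphic to **No** by [BH0, Theorem 6.7], and each interval $[x,sx)$ is isomorphic to $[0,1)$.

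Now treat the parameters $\varphi$ along a set-like well-order. The part of $S(\varphi)$ already labelled is an $s$-invariant initial segment with a cofinal subset, possibly empty. It is mapped isomorphically onto an initial segment of **No**. Both complements are isomorphic to $(\mathbf{No},x\mapsto x+1)$, so the labelling extends. Each extension is specified by a set of parameters, so this recursion is legitimate in NBG. ∎

## 6. Admissible embeddings

For a field embedding $\sigma$, put $\hat\sigma m=d(\sigma m)$. A strongly linear ordered field embedding $\sigma:K_F\to\mathbf{No}$ is *admissible* if:

- it commutes with $\mathbb L$;
- $\sigma(\partial f/\partial h)=\partial\sigma f/\partial\sigma h$ for $f,h\in K_F$ with $h\notin\mathbb R$;
- for every spine $(m_j)$ in $F$, the sequence $(\hat\sigma m_j)$ is eventually a twin of it.

It suffices to check the second condition for one $h$. Composites of admissible maps are admissible. An *admissible isomorphism* $K_F\to K_{F'}$ is an admissible bijection with admissible inverse. Let $G$ be the group of admissible automorphisms of **No**.

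**Proposition 14 (rigidity).** *An admissible $\tau:K_F\to\mathbf{No}$ that fixes some $y=\ell_\gamma\in F$ is the identity.*

*Proof.* The map $\tau$ commutes with $\partial_y$. By (F2) it fixes every $\ell_\beta\in F$. Apply Lemma 6 to the class of fixed monomials. Condition (i) follows from Lemma 4.

For (ii), take a spine in $F$ with all $\operatorname{supp}\varphi_j$ fixed. Then $(\tau m_j)$ is an orbit of its code $\Phi$. So $(\hat\tau m_j)$ is a twin of $(m_j)$ lying in $S(\Phi)$, and hence equals it. By Lemma 9, $\tau m_j=m_j(1+r_j)$ with $r_j\prec1$ for large $j$. Suppose no $r_j$ vanishes.

Taylor's formula for $L_{\alpha_j}E_{\beta_j}$ and its derivative gives
$$r_{j+1}\asymp r_j/h_j,\qquad \tau w(m_j)/w(m_j)-1\preccurlyeq r_j,$$
where $h_j=w(m_j)m_{j+1}/m_j\succcurlyeq m_{j+1}^{\pm1}$. Fix a large $j$, and $k\ge j+2$ with $m_k\succ1$. Then $r_k\prec1/h_j$, so $\log|r_k|\succ\log m_k$.

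On the other hand, divide (5) by $\partial y$. Every summand is $\preccurlyeq\partial_ym_k$, and $\tau$ multiplies it by $1+O(r_k)$. Thus $\partial(m_kr_k)\preccurlyeq r_k\partial m_k$. It follows that $\partial\log|r_k|\preccurlyeq\partial\log m_k$, a contradiction. ∎

Taylor expansions in this generality are studied in [BaM]. We need the following case.

**Proposition 15.** *Let $y=\ell_\gamma$ and $0\ne\varepsilon\prec y$. Then $F=F(y,\varepsilon)=\{m:\varepsilon\partial_ym\prec m\}$ is a convex subgroup containing $y$ and $d(\varepsilon)$. The formula*
$$T_\varepsilon f=\sum_k\varepsilon^k\partial_y^kf/k!$$
*defines an admissible embedding of $K_F$, with $\hat T_\varepsilon=\mathrm{id}$ and $T_\varepsilon f-f\sim\varepsilon\partial_yf$ for $f\notin\mathbb R$. Every $\sigma\in G$ with $\sigma y=y+\varepsilon$ extends $T_\varepsilon$.*

*Proof.* The first assertion follows from the H-field property. Put $e=d(\varepsilon)$, so that $\partial_ye\prec1$. We have
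$$e^{k+1}\partial_y^{k+1}=(e\partial_y-k\,\partial_ye)\,e^k\partial_y^k.$$
Apply Lemma 2 with $\theta(m)=\operatorname{supp}(e\partial_ym)\cup m\operatorname{supp}\partial_ye$, which lies in $F$ by Proposition 8. It shows that $(e^k\partial_y^km)_{k,\,m\in S}$ is summable for well-based $S\subseteq F$. The identity also shows that the nonzero terms $e^k\partial_y^kf$ decrease strictly for $\prec$. Multiplying by $(\varepsilon/e)^k$ preserves summability, by Neumann's lemma.

So $T_\varepsilon$ is strongly linear and has the stated asymptotics. It is multiplicative by Leibniz's rule, and $\partial_yT_\varepsilon f=(1+\partial_y\varepsilon)T_\varepsilon\partial_yf$.

Let $g\in\mathbb L$ and $f\in K_F\cap\mathbf P$. The identity $T_\varepsilon(g(f))=g(T_\varepsilon f)$ is Faà di Bruno's formula, provided the family
$$f^ng^{(n)}(f)\prod_{i=1}^n(\varepsilon^{k_i}\partial_y^{k_i}f/f)\qquad(n\ge0,\ k_i\ge1)$$
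is summable. The products are summable by Neumann's lemma. The supports of all $L_0^n\cdot g^{(n)}$ lie in $\operatorname{supp}g$ times the monoid generated by a well-based set of monomials $L_0L_\rho'/L_\rho\preccurlyeq1$. So the first factors have supports in one well-based set, and summability follows.

For the last assertion, apply Proposition 14 to $\sigma^{-1}T_\varepsilon$. ∎

## 7. The extension theorem

**Theorem 16.** *Suppose $F$ has a cofinal subset. Every admissible isomorphism $\sigma:K_F\to K_{F'}$ extends to an element of $G$ mapping $\mathbf{Mo}$ into $\mathbf{Mo}\cdot K_{F'}$.*

*Proof.* A *state* is a class $M$ with $F\subseteq M\subseteq\mathbf{Mo}$, together with a strongly linear extension of $\sigma$ to $\mathbb R[[M]]$, satisfying the following.

- **(M1)** For $m,n\in M$, we have $0<\sigma m\in\mathbf{Mo}\cdot K_{F'}$, and $m\prec n$ implies $\sigma m\prec\sigma n$.
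- **(M2)** For $m\in M$, we have $\log m\in\mathbb R[[M]]$ and $\sigma\log m=\log\sigma m$.
- **(M3)** Let $a\in\mathbf{Mo}_\alpha$, $\alpha\ge\omega$, and suppose $L_\gamma a\in M$ for some $\gamma<\alpha$. Then $L_\alpha a\in\mathbb R[[M]]$. Moreover, for all large $\gamma<\alpha$, we have $L_\gamma a\in M$ and $\sigma L_\gamma a=L_\gamma E_\alpha\sigma L_\alpha a$.
- **(M4)** Each spine in $M\setminus F$, with code $\Phi$, is eventually mapped by $\sigma$ onto a twin with code $\Phi^\sigma$. Here $\Phi^\sigma$ has $\sigma\varphi_j$ in place of $\varphi_j$.

The class $M=F$ is a state. In any state, for $1\prec n\in M$ and $v=L_\alpha d_\alpha n$,
$$d(L_\gamma n)\in M,\quad\sigma d(L_\gamma n)\asymp L_\gamma\sigma n,\qquad v\in\mathbb R[[M]],\quad\sigma n\approx_\alpha E_\alpha\sigma v.\tag{7}$$
This follows by induction. The first two assertions for all $\gamma<\alpha$ give the last two by (M3). These give the first two for $\gamma=\alpha$, and then for all $\gamma<\alpha\omega$ by iteration. In particular, $M$ is closed under children.

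By (M2), $m/n\in F$ implies $\sigma m=\sigma(m/n)\sigma n$, and $m/n\succ F$ implies $\sigma m/\sigma n\succ F'$. Thus distinct $F$-cosets have images supported in distinct $F'$-cosets, in the same order. Within one coset, summability follows from strong linearity on $K_F$. So these two implications alone guarantee strong linearity, and increasing unions of states are states.

**Step 1: exponentials.** We may adjoin any monomials $m$ with $\log m\in\mathbb R[[M]]$, putting $\sigma m=\exp\sigma\log m$. Every monomial of $\sigma\log m$ is infinite or lies in $F'$, which gives (M1). The coset argument gives strong linearity. If a new $m$ equals $L_\gamma a$, then $L_{\gamma+1}a$ is old, which gives (M3). Children of new monomials are old, which gives (M4).

After each extension we use this step to close $M$ under multiplication by $F$. Our states then have the form $M=FY$ for a set $Y$, and are coded by sets.

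**Step 2: hyperexponentials.** *If $a\in\mathbf{Mo}_\alpha$ and $u=L_\alpha a\in\mathbb R[[M]]$, then some extension contains $a$.*

Induct on $\alpha\ge\omega$. If some $L_\gamma a$ with $\gamma<\alpha$ is in $M$, undo the terms of the Cantor normal form of $\gamma$ one at a time, using smaller strengths. Otherwise adjoin all $L_\gamma a$, with images $L_\gamma A$, where $A=E_\alpha\sigma u$.

Let $1\prec n\in M$ and $v=L_\alpha d_\alpha n$. By (7), no shift $E_\alpha(u-k)$ of $a$ is $\approx_\alpha n$. So $p=d(u-k-v)\in M$ satisfies $p\succ1/L_\gamma n$ for all $\gamma<\alpha$. Then $\sigma p\succ1/L_\gamma\sigma n$ for all such $\gamma$. This is clear if $p\succcurlyeq1$; otherwise compare $d(\log p)$ with $d(L_\gamma n)$ and use (7). By (F4), $E_\alpha(\sigma u-k)\not\approx_\alpha\sigma n$, and their order is given by the sign of $u-k-v$. Thus the order between $n$ and each $L_\gamma a$ is preserved.

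In particular, all $L_\gamma A$ dominate $F'$, and they dominate $1/\sigma p$ for $p\in\operatorname{supp}u$. Since $\operatorname{supp}\sigma p\subseteq\hat\sigma(p)F'$, (F4) gives $A\in\mathbf{Mo}_\alpha$. This proves (M1) and strong linearity. Conditions (M2) and (M4) hold as before.

For (M3), suppose $L_\gamma c=L_\rho a$, where $c\in\mathbf{Mo}_{\alpha'}$, $\gamma<\alpha'$ and $\rho<\alpha$. If $\alpha'>\alpha$, then $L_{\gamma+\alpha}c=d(u)$ is old, so (M3) already holds for $c$. If $\alpha'\le\alpha$, write $\rho=\alpha'\xi+\rho'$ with $\rho'<\alpha'$. Then $c$ is an $\alpha'$-shift of $L_{\alpha'\xi}a$. For the latter, (M3) holds by construction and (F2), and (M3) is invariant under shifts.

We can now traverse any edge: in one direction by Steps 1 and 2, and in the other by (M2) and (M3). Since $F$ meets the family of $\omega$, *any monomial whose children lie in $M$ can be adjoined.*

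**Step 3: spines.** *If a spine $P=(m_j)$ has code $\Phi$ with all $\varphi_j\in\mathbb R[[M]]$, then some extension meets $P$.*

Whenever $\iota_{j+1}=-1$, first adjoin $E_{\alpha_j}\varphi_j$ and the monomials $1/L_\gamma E_{\alpha_j}\varphi_j$ for large $\gamma<\alpha_j$. We may assume that still no $m_j$ is in $M=FY$. Below, $J_j,J_j^+,O_j$ refer to $\Phi^\sigma$, while $u_j,N_j$ refer to $\Phi$.

Let $C_j$ be the class of $x>0$ such that, for all $n\in M$,
$$n\prec m_j\Rightarrow\sigma n\prec x,\qquad n\succ m_j\Rightarrow\sigma n\succ x.$$
A monomial $n$ violating this is a *$j$-witness* for $x$. Since $F$ has a cofinal subset, $C_j$ is a nonempty cut defined by sets. Also $C_{j+1}\subseteq J_j^+$. The upper bound holds because $m_{j+1}\prec F\operatorname{supp}\varphi_j$, and (6) holds by the preliminary adjunctions.

*Descent. If $x'\in J_j$ and $n$ is a $j$-witness for $\Phi_j^\sigma(x')$, then $N_j(n)>0$ and $d(N_j(n))$ is a $(j+1)$-witness for $x'$.*

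If $\alpha_j>1$, a witness is necessarily infinite. Put $v=u_j(n)$, $r=N_j(n)$, $u=\varphi_j+\epsilon_jm_{j+1}$ and $U=\sigma\varphi_j+\epsilon_jx'$. By (M2) and (7), $r\in\mathbb R[[M]]$ and
$$E_{\beta_j}\sigma n\approx_{\alpha_j}E_{\alpha_j}\sigma v,\qquad v-u=\epsilon_j(r-m_{j+1}),\qquad\sigma v-U=\epsilon_j(\sigma r-x').\tag{8}$$
Suppose that $r\le0$ or that $d(r)$ is not a witness. Then the last two differences have the same nonzero sign, and $\sigma v-U\succcurlyeq x'$. By Lemma 9, $\sigma n$ compares with $\Phi_j^\sigma(x')$, for $\prec$, just as $n$ compares with $m_j$. So $n$ is not a witness. This proves descent.

It follows that $\Phi_j^\sigma(C_{j+1})\subseteq C_j$. Intersecting as in Lemma 11(a) gives a strict orbit with all $z_j\in C_j$. By Lemma 10, $\Phi^\sigma$ is realized by a spine disjoint from $F'$. It is exceptional exactly when $\Phi$ is. Let $Q=(q_j)\in S(\Phi^\sigma)$ be the twin of $P$, and let $(x_j)$ be an orbit with $d(x_j)=q_j$.

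*Claim: $x_k\in C_k$ for all large $k$.*

Otherwise descent gives $j$-witnesses $n_j$ for $x_j$, for all $j\ge k$. Up to $\asymp$, the number $\sigma n_j$ lies between $x_j$ and $z_j$, so $\sigma n_j\in O_j$. Hence $R=(n_j)$ is a thread for $\Phi$.

If $\Phi$ is ordinary, we show that this thread is eventually strict. Suppose $n_{j+1}\succcurlyeq p\in\operatorname{supp}\varphi_j$. Then $z_{j+1}\prec\sigma p\preccurlyeq\sigma n_{j+1}$, so $\hat\sigma p\in O_{j+1}$. Thus $\hat\sigma p$ starts a path with a tail in $S(\Phi^\sigma)$. By Lemma 12, this path avoids $F'$. The coset $\hat\sigma(p)F'$ contains some $q\in\operatorname{supp}\sigma\varphi_j$. The series $\log q$ and $\log\hat\sigma p$ agree outside $F'$, so $q$ starts a path with the same tail. For large $j$ this contradicts Lemma 11(b).

In both the ordinary and the exceptional case, Lemma 10 now gives $R\in S(\Phi)$. By (8) and Lemma 9, $\hat\sigma R$ is the sequence of dominant monomials of the orbit starting at $\sigma n_k$. So $\hat\sigma R\in S(\Phi^\sigma)$. Moreover $\hat\sigma R\equiv R$, by (M4) or by admissibility on $K_F$. Since $R\ne P$ and $Q\equiv P$, Proposition 13 shows that for large $j$, $\hat\sigma n_j$ compares with $q_j$ as $n_j$ does with $m_j$. So $n_j$ is not a witness. This proves the claim.

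The orbit $(x_j)$ is therefore eventually strict, and $Q$ has code exactly $\Phi^\sigma$. For large $j$, adjoin $m_j$ with image $q_j$. If $\alpha_j>1$, also adjoin $L_\gamma a_j$ for $\beta_j\le\gamma<\alpha_j$, with image $L_\gamma E_{\beta_j}q_j$.

List the new monomials by $j$ and then by $\gamma$. Their logarithms decrease strictly for $\prec$. The same holds for their images, with the same signs. So the order among new monomials is preserved.

Their order relative to $M$ is preserved as well. For $m_j$ this is the claim. For $L_\gamma a_j$, apply the computation (8), with $x'=q_{j+1}$, to $v+k$ for each integer $k$. It shows that an old $n\succ1$ compares with each shift of $a_j$, modulo $\approx_{\alpha_j}$, just as their images do.

The new images are monomials, so (M1) and strong linearity follow, and (M2) is clear. Condition (M3) is checked as in Step 2; the case $\alpha'>\alpha_j$ cannot occur because $a_j$ is primitive. An infinite path that avoids the old $M$ is eventually a reindexing of $P$, which gives (M4).

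**Step 4: conclusion.** Given a monomial $m$, let $X$ be the set consisting of $1$, $m$ and the descendants of $m$. Extend the state for as long as $M\cap X$ can be enlarged, taking unions at limits. By Steps 1–3 and Lemma 6, this process ends with $X\subseteq M$. Doing this along a well-order of $\mathbf{Mo}$ yields a state with $M=\mathbf{Mo}$.

By (M2) and Lemma 1(c), $\sigma$ is now a field embedding commuting with $\mathbb L$. It sends spines to twins, since a spine either avoids $F$ or eventually lies in $F$.

For the chain rule, fix $y=\ell_\gamma\in F$ and consider the $f$ with $\partial\sigma f=\sigma(\partial_yf)\,\partial\sigma y$. This class contains $K_F$ and is closed under infinite sums, $\exp$, and all $L_\rho$ and $E_\rho$. That gives Lemma 6(i). Condition (ii) follows by applying $\sigma$ to (5) divided by $\partial y$, and using (M4).

So $\sigma$ is admissible. Extend the original $\sigma^{-1}$ in the same way. Both composites fix $y$, so they are the identity by Proposition 14. ∎

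## 8. Proof of the Theorem

**Proposition 17.** *For each $b\in\mathbf P$ there is exactly one $\sigma_b\in G$ with $\sigma_b\omega=b$.*

*Proof.* Uniqueness is Proposition 14. For existence, choose $y=\ell_\gamma$ with $L_\gamma b=y+\delta$ and $\delta\prec1$. It suffices to prove the following, by induction on the order type of $\operatorname{supp}\delta$:

> Some $\sigma\in G$ sends $y$ to $y+\delta$ and maps $\mathbf{Mo}$ into $\mathbf{Mo}\cdot K_H$, where $H=\langle y,\operatorname{supp}\delta\rangle$.

A related decomposition of $\delta$ is used in [B3] to construct inverses. Assume $\delta\ne0$. For each proper truncation $\delta_\zeta$ of $\delta$, let $\sigma_\zeta$ be given by induction, and put
$$\varepsilon_\zeta=\sigma_\zeta^{-1}(\delta-\delta_\zeta),\qquad F_\zeta=\langle y,d(\varepsilon_\zeta)\rangle,\qquad H_\zeta=\langle y,d(\delta-\delta_\zeta)\rangle.$$
Then $H=\bigcup H_\zeta$ and $\hat\sigma_\zeta F_\zeta=H_\zeta$. Since $\operatorname{supp}\delta_\zeta\subseteq H_\zeta$, we have $\sigma_\zeta K_{F_\zeta}\subseteq K_{H_\zeta}$. By Proposition 15,
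$$\tau_\zeta f=\sigma_\zeta T_{\varepsilon_\zeta}f=\sum_k\sigma_\zeta(\partial_y^kf)(\delta-\delta_\zeta)^k/k!$$
defines an admissible embedding $K_{F_\zeta}\to K_H$ sending $y$ to $y+\delta$.

For $\eta>\zeta$, apply Proposition 15 to $\sigma_\zeta^{-1}\sigma_\eta$. On $K_{F_\zeta}$ it gives
$$\sigma_\eta f=\sum_k\sigma_\zeta(\partial_y^kf)(\delta_\eta-\delta_\zeta)^k/k!.$$
Hence $\hat\sigma_\eta=\hat\sigma_\zeta$ on $F_\zeta$, and $F_\zeta\subseteq F_\eta$. By the binomial theorem, $\tau_\eta$ extends $\tau_\zeta$. Let $F=\bigcup F_\zeta$, and let $\tau$ be the union of the $\tau_\zeta$.

If $F$ is not one of the $F_\zeta$, we extend $\tau$ to $K_F$. Let $S\subseteq F$ be well-based and let $h\in H$. For large $\zeta$, the elements of $S\setminus F_\zeta$ have images $\prec h$. So $(\tau m)_{m\in S}$ is summable above every $h\in H$, and is therefore summable. This defines a strongly linear field embedding $K_F\to K_H$ with cofinal image.

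The subfield $\bigcup K_{F_\zeta}$ is dense in $K_F$. In the order topologies of $K_F$ and $K_H$, the map $\tau$ is continuous, and so are the elements of $\mathbb L$, by Taylor's formula. The derivation $\partial_y$ is continuous too, since $\partial_yr\prec|r|^{1/2}$ for $0\ne r\prec1$. Every spine in $F$ lies in some $F_\zeta$. Hence $\tau$ is admissible.

In either case $\hat\tau:F\to H$ is bijective, so $\tau$ has a strongly linear inverse by Lemma 3. This inverse sends spines to twins, since $\hat\tau^{-1}=\hat\sigma_\zeta^{-1}$ on $H_\zeta$. Theorem 16 completes the induction. ∎

*Set-theoretic remark.* This induction needs no quantification over classes. To show that a given monomial is fixed, the proof of Proposition 14 uses only a set of instances of admissibility. So if $\sigma_b$ exists, then $\sigma_bm=c$ is equivalent to the following first-order condition: every set of numbers is contained in the domain of a set-sized partial map that sends $\omega$ to $b$, sends $m$ to $c$, and satisfies all instances of admissibility within its domain. Thus the $\sigma_b$ are uniformly definable.

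Define $f\circ b=\sigma_bf$. Part 1 of the Theorem is Proposition 8.

**Parts 2–4.** Parts 2 and 4 follow from admissibility. Part 3 follows from uniqueness, because $\sigma_c\sigma_b$ sends $\omega$ to $b\circ c$.

**Part 6.** Put $\varepsilon=\sigma_b^{-1}\delta$, so that $\sigma_{b+\delta}=\sigma_b\sigma_{\omega+\varepsilon}$. For $\delta\ne0$, the hypotheses say that $\varepsilon\prec\omega$ and $f\in K_{F(\omega,\varepsilon)}$. Apply Proposition 15.

**Part 5.** Let $\mathrm{id}\ne\sigma\in G$. By Proposition 17, $\sigma$ fixes no element of $\mathbf P$. We claim that if $f\sim h$ in $\mathbf P$, then $\sigma f-f$ and $\sigma h-h$ have the same sign.

After conjugating by $\sigma_f$, we may assume $f=\omega$. The claim is clear if $\sigma\omega\not\sim\omega$. Otherwise write $\sigma\omega=\omega+\varepsilon$ and put $F=F(\omega,\varepsilon)$. Write $h=h_1+h_2$ with $h_1\in K_F$ and $h_2\prec F$. Then $\sigma h_1-h_1\sim\varepsilon\partial h_1\sim\varepsilon$, while $h_2\prec\varepsilon$ and $\sigma h_2\prec\varepsilon$. This proves the claim.

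The sign of $\sigma f-f$ is also unchanged when $f$ is replaced by $L_\gamma f$, and $L_\gamma f\sim\ell_\gamma$ for large $\gamma$. So this sign is constant on $\mathbf P$. For $b<c$, take $\sigma=\sigma_b^{-1}\sigma_c$. We get $f\circ b<f\circ c$ for all $f\in\mathbf P$. Any other $f$ with $\partial f>0$ has the form $r-1/h$ with $r\in\mathbb R$ and $h\in\mathbf P$, so it is increasing too.

**Part 7.** By Proposition 17 and parts 2 and 5, $(\mathbf P,\circ,<)$ is a bi-ordered group. Let $b>\omega$, $\sigma=\sigma_b$ and $\Delta=\sigma-1$. If $m\prec n\ne1$, apply part 5 to $\pm(n-rm)$ for all real $r$; this gives $\Delta m\prec\Delta n$. We show that $m\mapsto d(\Delta m)$ maps $\mathbf{Mo}\setminus\{1\}$ onto $\mathbf{Mo}$.

Choose $y=\ell_\gamma$ with $\sigma y=y+\varepsilon$ and $\varepsilon\prec1$, and put $F=F(y,\varepsilon)$. For $t\in F$, choose $m\ne1$ with $\varepsilon\partial_ym\asymp t$. By Proposition 8, $m$ lies in $\langle F,d(\log m)\rangle$, which forces $m\in F$. So $\Delta m\asymp t$. Let $m_0$ be the monomial obtained for $t=1$; then $m_0\succ y$.

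If $m\notin F$, then $\varepsilon\partial_y\log m\succcurlyeq1$, so $\log m\succcurlyeq m_0$. Hence $\Delta\log m\succcurlyeq1$, and $\sigma m\not\sim m$. Therefore $\Delta m\asymp\sigma m$ for $m\succ F$, and $\Delta m\asymp m$ for $m\prec F$. Since $\hat\sigma$ permutes the monomials above $F$, surjectivity follows.

By Lemma 3, some $f$ with $d(f)=m_0$ satisfies $\Delta f=1$. By part 5, $f$ is positive. Thus $f\in\mathbf P$ and $f\circ b=(\omega+1)\circ f$, so $b$ is conjugate to $\omega+1$. ∎
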